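\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\proof}{\noindent{\it Proof: }}
\newcommand{\proofbox}{\mbox{ $\Box$}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ko}{\mathcal{K}_o^n}
\newcommand{\Koo}{\mathcal{K}_{(o)}^n}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\D}{\mathcal{D}'(\R)}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\nc}{\mathrm{nc}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GL}{\mathrm{GL}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}

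\title{A complex centro-affine Hadwiger theorem:\\ $\SL(m,\C)$-equivariant valuations without translation covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $m\geq 2$, all continuous $\SL(m,\C)$-equivariant valuations on convex bodies in $\C^m$ containing the origin in their interiors are classified. The values may lie in any finite dimensional representation, and nothing is assumed about translations. In contrast with the case of $\SL(2m,\R)$, the answer depends on arbitrary continuous functions of one variable. Real valued valuations depend on five such functions, one of which is integrated against the Cauchy--Leray form. Explicit generators are given for symmetric tensors of every rank, and the tensor valuations on bodies that may have the origin on their boundary are classified as well.
\end{abstract}

\section{Introduction}

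Let $\K^n$ be the space of non-empty compact convex subsets of $\R^n$ with the Hausdorff metric. We write $\Ko$ for the bodies containing the origin $o$, and $\Koo$ for those containing $o$ in their interior. A map $Z$ from one of these classes to a vector space $W$ is a \emph{valuation} if
$$
Z(K)+Z(L)=Z(K\cup L)+Z(K\cap L)
$$
whenever all four sets belong to the class. If a group $G\subset\GL(n,\R)$ acts linearly on $W$, then $Z$ is \emph{$G$-equivariant} if $Z(gK)=gZ(K)$ for $g\in G$. The principal example of $W$ is the space $\T^r(\R^n)$ of real symmetric tensors of rank $r$.

Hadwiger's characterization of the intrinsic volumes \cite{Had57} assumes translation invariance, and so does most of the theory that grew out of it. Many functionals of affine convex geometry, such as the volume of the polar body $K^*$, depend on the position of the origin and are natural only on $\Koo$. Their classification was begun by Ludwig \cite{Lud02} and by Ludwig and Reitzner \cite{LuR10}, and Haberl and Parapatits completed it in the real valued case with the centro-affine Hadwiger theorem \cite{HaP14}. They then classified the measurable tensor valuations on polytopes \cite{HaP17}. For continuous valuations, their results read as follows.

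\begin{theo}[Haberl, Parapatits]
\label{HP}
Let $n\geq3$. The space of continuous $\SL(n,\R)$-equivariant valuations $\Koo\to\T^r(\R^n)$ has dimension $3$ if $r=0$, dimension $1$ if $r=1$, and dimension $2$ if $r\geq2$. For $r=0$ it is spanned by $1$, $V(K)$ and $V(K^*)$.
\end{theo}

From now on $n=2m$, $m\geq2$, and $\R^n=\C^m$. The study of valuations compatible with $\SL(m,\C)$ started with the work of Abardia and Bernig \cite{AbB11} and Abardia \cite{Aba12} on translation invariant Minkowski valuations. For tensors, the following was proved in \cite{ABDK}. Here translation covariance means that $Z(K+y)=\sum_jZ^{r-j}(K)\odot y^j/j!$ for suitable valuations $Z^{r-j}$.

\begin{theo}[Abardia-Ev\'equoz, B\"or\"oczky, Domokos, Kert\'esz]
\label{ABDK}
A continuous, $\SL(m,\C)$-equivariant and translation covariant valuation $\K^n\to\T^r(\C^m)$ is a multiple of $\int_Kx^r\,dx$ if $r\geq1$, and a linear combination of $1$ and $V$ if $r=0$.
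\end{theo}

The translation invariant tensor valuations for the unitary group were subsequently counted in \cite{BDS21}. To our knowledge, the complex counterpart of Theorem~\ref{HP} itself, where no translation hypothesis is made, has been open even for $r=0$. As pointed out in \cite{ABDK}, the method of \cite{HaP17} relies on the transitivity of $\SL(n,\R)$ on simplices of given volume, which fails for $\SL(m,\C)$.

In this paper we obtain this counterpart, for every finite dimensional representation. The agreement between the real and the complex group seen in Theorem~\ref{ABDK} turns out to be caused by translation covariance: without it, the complex group has an infinite dimensional space of valuations.

\medskip
We need some notation. Let $\langle x,u\rangle=\sum_jx_j\bar u_j$. The normal cycle $\nc(K)\subset S\R^n=\R^n\times S^{n-1}$ consists of the pairs $(x,u)$ where $u$ is an outer unit normal of $K$ at $x$. For $K\in\Koo$ it lies in
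$$
M=\{(x,u)\in S\R^n:\ \Re\langle x,u\rangle>0\}.
$$
On $M$ we put
$$
t=\frac{\Im\langle x,u\rangle}{\Re\langle x,u\rangle},\qquad
\zeta=\frac{\langle\,\cdot\,,u\rangle}{\langle x,u\rangle}\in(\C^m)^*.
$$
Then $(t,x,\zeta)$ identifies $M$ with $\R\times X$, where $X=\{(x,\zeta):\zeta(x)=1\}$. The group $\GL(m,\C)$ preserves $t$. The group $\SL(m,\C)$ is transitive on $X$, and the stabilizer of the base point $(e_1,e_1^*)$ is $H\cong\SL(m-1,\C)$. The following forms on $X$ are $\SL(m,\C)$-invariant:
\begin{gather*}
a=\sum_j\zeta_j\,dx_j,\qquad \sigma=da,\qquad \beta=\Im a,\\
\Theta=\iota_x(dx_1\wedge\dots\wedge dx_m),\qquad
\Theta^*=\iota_\zeta(d\zeta_1\wedge\dots\wedge d\zeta_m).
\end{gather*}
At the base point, let $\Lambda$ be the complex exterior algebra generated by $dx_j,d\zeta_j$, $2\leq j\leq m$. There $\sigma=\sum_{j\geq2}d\zeta_j\wedge dx_j$. For $0\leq k\leq m-1$, let $P^k=\{\psi\in\Lambda^k:\sigma^{m-k}\wedge\psi=0\}$ be the space of primitive $k$-forms.

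By a representation we mean a continuous linear action of $\SL(m,\C)$, regarded as a real Lie group, on a finite dimensional complex vector space $W$. Real representations are covered by complexification. Let $E(W)$ be the space of equivariant $W$-valued $(n-2)$-forms on $X$ whose value at the base point lies in $\bigoplus_k(\sigma^{m-1-k}\wedge P^k\wedge\overline{P^k})\otimes W$. Its dimension is
$$
N(W)=\sum_{k=0}^{m-1}\dim\big(P^k\otimes\overline{P^k}\otimes W\big)^H .
$$

\begin{theo}
\label{main}
Let $m\geq2$ and let $W$ be a representation. A map $Z:\Koo\to W$ is a continuous $\SL(m,\C)$-equivariant valuation if and only if there is a continuous function $\eta:\R\to E(W)$ such that
$$
Z(K)=Z_\eta(K):=\int_{\nc(K)}a\wedge\eta(t)\qquad\mbox{for all }K\in\Koo.
$$
The functions $\eta$ with $Z_\eta=0$ are smooth and form a vector space of dimension $N(W)$.
\end{theo}

For the trivial representation this gives a complex centro-affine Hadwiger theorem. We write $\nu$ for the outer unit normal and $\Hm^{n-1}$ for the Hausdorff measure. Homogeneity always refers to positive factors.

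\begin{theo}
\label{scalar}
Let $m\geq2$. A map $Z:\Koo\to\R$ is a continuous $\SL(m,\C)$-invariant valuation if and only if
\begin{align*}
Z(K)={}&\int_{\partial K}F_1(\langle x,\nu\rangle)\,d\Hm^{n-1}
+\int_{\partial K^*}F_2(\langle x,\nu\rangle)\,d\Hm^{n-1}\\
&+\Re\int_{\nc(K)}f_3(t)\,\beta\wedge\Theta\wedge\overline{\Theta^*}
+\int_{\nc(K)}f_4(t)\,\beta\wedge(d\beta)^{m-1},
\end{align*}
where $F_1,F_2:\{\Re z>0\}\to\R$ are continuous and $1$-homogeneous, and $f_3:\R\to\C$ and $f_4:\R\to\R$ are continuous. The right hand side vanishes identically exactly when $F_1$ and $F_2$ are multiples of $\Im z$, $f_3$ is constant, and $f_4$ is a multiple of $\Im(1+it)^m$. The $\GL(m,\C)$-invariant valuations are precisely those given by the last integral.
\end{theo}

Up to constant factors, the three valuations of Theorem~\ref{HP} correspond to $F_1=\Re z$, $F_2=\Re z$ and $f_4=\Re(1+it)^m$. On a smooth boundary, $(t+i)^m\beta\wedge(d\beta)^{m-1}$ is a constant multiple of the Cauchy--Fantappi\`e--Leray kernel \cite{Ler59} with pole at $o$. Thus the Euler characteristic enters as Leray's reproducing formula for the constant function.

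For tensors, we use that $\T^r(\C^m)\otimes\C$ is the direct sum of the representations $W_{p,q}=S^p\C^m\otimes\overline{S^q\C^m}$, $p+q=r$, where $S^p$ is the symmetric power over $\C$. Consider the $\C^m$-valued forms
$$
Dx=dx-a\,x,\qquad Y=\zeta\wedge d\zeta\wedge\dots\wedge d\zeta .
$$
Here $Y$ has $m-2$ factors $d\zeta$, and $\bigwedge^{m-1}(\C^m)^*$ is identified with $\C^m$. Multiplying values by the symmetric product, we define sets of $S^p\C^m$-valued forms by
$$
\mathcal G_p=\begin{cases}
\{x^p,\ x^p\Theta,\ x^p\Theta^*,\ x^{p-1}Dx,\ x^{p-1}Y,\ x^{p-2}\,Y\wedge Dx\}&\mbox{if }m\geq3,\\
\{x^{p-j}Y^j,\ x^{p-j}Y^j\Theta,\ x^{p-j}Y^j\Theta^*:\ 0\leq j\leq p\}&\mbox{if }m=2,
\end{cases}
$$
where terms with a negative exponent are omitted.

\begin{theo}
\label{tensor}
Let $m\geq2$. The continuous $\SL(m,\C)$-equivariant valuations $\Koo\to W_{p,q}$ are exactly the sums of the integrals
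$$
\int_{\nc(K)}f_{A,B}(t)\,a\wedge\sigma^{m-1-k}\wedge A\wedge\bar B ,
$$
where $A\in\mathcal G_p$ and $B\in\mathcal G_q$ have the same degree $k$, and $f_{A,B}:\R\to\C$ is continuous. The number $N(\T^r(\C^m)\otimes\C)$ of functions needed for rank $r$ is
$$
\begin{array}{c|cccc}
&r=0&r=1&r=2&r\geq3\\ \hline
m\geq4&5&10&21&12r-4\\
m=3&5&10&23&14r-6\\
m=2&5&20&50&5\binom{r+3}{3}
\end{array}
$$
\end{theo}

Most of these families disappear when the origin may reach the boundary. In the next theorem, an integral over $\partial K$ counts both sides of $K$ if $\dim K=n-1$, and is zero if $\dim K<n-1$. For $\nu\in\C^2$ we set $\nu^\sharp=(-\bar\nu_2,\bar\nu_1)$.

\begin{theo}
\label{boundary}
Let $m\geq2$ and $r\geq0$. A map $Z:\Ko\to\T^r(\C^m)$ is a continuous $\SL(m,\C)$-equivariant valuation if and only if
$$
Z(K)=c+\sum_{j=0}^r\int_{\partial K}F_j(\langle x,\nu\rangle)\,x^{r-j}\odot(ix)^j\,d\Hm^{n-1}+Z'(K).
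$$
Here $c\in\R$ is zero unless $r=0$, and the $F_j:\{\Re z\geq0\}\to\R$ are continuous and $1$-homogeneous. If $m\geq3$, then $Z'=0$. If $m=2$, then
$$
Z'(K)=\sum_{j=0}^{r-1}\int_{\partial K}x^{r-1-j}\odot(ix)^j\odot\big(f_j(\langle x,\nu\rangle)\,\nu^\sharp\big)\,d\Hm^3
$$
with continuous $0$-homogeneous functions $f_j:\{\Re z\geq0\}\setminus\{0\}\to\C$.
\end{theo}

The moment tensor of Theorem~\ref{ABDK} is the case in which $F_0$ is a multiple of $\Re z$ and everything else vanishes. We do not weaken continuity to measurability, and we do not treat bodies that miss the origin.

\medskip
In \cite{ABDK}, equivariance forces smoothness. This is false here, since $\eta$ is merely continuous. We therefore follow the order of argument used by Alesker and Faifman \cite{AlF14} for the Lorentz group: first find all equivariant distributional objects, then decide which of them are continuous valuations. The description of smooth valuations by Rumin's differential \cite{Rum94} is due to Bernig and Br\"ocker \cite{BeB07}. Normal cycles were used to construct centro-affine valuations by Henkel and Wannerer \cite{HeW}. Continuous valuations without translation invariance also occur in the recent proofs of the spherical Hadwiger theorem by Knoerr \cite{Kno26} and by Wang and Wu \cite{WaW26}; the former uses smoothing by a group action on polytopes. The step that is specific to the complex group is the continuity of $\eta$. It is detected on convex hypersurfaces ruled by logarithmic spirals, on which $t$ is constant.

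Section~\ref{sec-proof} reduces Theorem~\ref{main} to three propositions, which are proved in Sections~\ref{sec-currents}, \ref{sec-forms} and \ref{sec-regularity}. Theorems~\ref{scalar} and \ref{tensor} are derived in Section~\ref{sec-explicit}, and Theorem~\ref{boundary} in Section~\ref{sec-boundary}.

\section{Proof of Theorem~\ref{main}}
\label{sec-proof}

We put $G=\SL(m,\C)$ and fix $W$. A body is called \emph{smooth} if its boundary is $C^\infty$ with positive curvature. We refer to \cite{Sch14} for facts on convex bodies.

The contact form of $S\R^n$ is $\alpha_0=\Re\langle dx,u\rangle$. On $M$ it is a positive multiple of the invariant form
$$
\alpha=\Re\big((1+it)a\big).
$$
Normal cycles annihilate exact forms and multiples of $\alpha_0$ and $d\alpha_0$. They are natural under linear maps of positive determinant, and their mass is bounded on bounded families of bodies. Integration of a smooth form over $\nc(K)$ is a continuous valuation \cite{AlFu08}. By uniform approximation, the same holds on $\Koo$ for any continuous form on $M$. Hence each $Z_\eta$ is a continuous equivariant valuation.

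Let $\A^k$ be the space of $G$-equivariant $W$-valued $k$-forms on $M$ with distributional coefficients. As $G$ is transitive on $X$, these are the finite sums of terms $f(t)\psi$ and $f(t)\,dt\wedge\psi$, where $f\in\D$ and $\psi$ is a smooth equivariant form on $X$. We set
$$
\I^k=\alpha\wedge\A^{k-1}+d\alpha\wedge\A^{k-2}.
$$

Such forms can be integrated over normal cycles after averaging. For $\rho\in C_c^\infty(\R^n)$, let $\K_\rho$ be the set of $K$ with $K+z\in\Koo$ for all $z\in\operatorname{supp}\rho$. It is open, and closed under Minkowski convex combinations. Writing $\ell_z(x,u)=(x+z,u)$, we define
$$
Z_\rho(K)=\int\rho(z)Z(K+z)\,dz,\qquad \omega_\rho=\int\rho(z)\,\ell_z^*\omega\,dz .
$$
The function $z\mapsto t(x+z,u)$ is a submersion. So for $\omega\in\A^k$, the form $\omega_\rho$ is smooth on an open set containing $\nc(K)$ for all $K\in\K_\rho$, and it depends continuously on the coefficients $f\in\D$. Averaging commutes with $d$ and preserves divisibility by $\alpha_0$.

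We say that $\omega\in\A^{n-1}$ \emph{represents} $Z$ if, for every $\rho$,
\begin{equation}
\label{represent}
Z_\rho(K)-\int_{\nc(K)}\omega_\rho\quad\mbox{does not depend on }K\in\K_\rho .
\end{equation}
This property is unaffected by adding an element of $\I^{n-1}+d\A^{n-2}$ to $\omega$. By Stokes' theorem, closed forms represent the zero valuation.

\begin{prop}
\label{current}
\begin{description}
\item[(a)] For every continuous equivariant valuation $Z:\Koo\to W$ there is a closed $T\in\A^n$ such that each $\omega\in\A^{n-1}$ with $d\omega=T$ represents $Z$.
\item[(b)] A form in $\A^{n-1}$ that represents zero is congruent to a closed form modulo $\I^{n-1}$.
\end{description}
\end{prop}

\begin{prop}
\label{algebra}
\begin{description}
\item[(a)] Every closed form in $\A^n$ belongs to $d\A^{n-1}$.
\item[(b)] Modulo $\I^{n-1}+d\A^{n-2}$, every form in $\A^{n-1}$ is congruent to $a\wedge\eta(t)$ for some $\eta\in\D\otimes E(W)$.
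\item[(c)] Let $\mathcal N$ be the space of those $\eta\in\D\otimes E(W)$ for which $a\wedge\eta(t)$ is congruent to a closed form modulo $\I^{n-1}$. Its elements are smooth, and $\dim\mathcal N=N(W)+\dim W^G$.
\end{description}
\end{prop}

\begin{prop}
\label{regularity}
If $\eta\in\D\otimes E(W)$ and $a\wedge\eta(t)$ represents a continuous valuation, then $\eta$ is a continuous function.
\end{prop}

\noindent{\bf Proof of Theorem~\ref{main} from these propositions: }
Let $Z$ be a continuous equivariant valuation. By Proposition~\ref{current}(a) and Proposition~\ref{algebra}(a), (b), it is represented by some $a\wedge\eta(t)$. By Proposition~\ref{regularity}, $\eta$ is continuous. Letting $\rho$ run through an approximate identity in \eqref{represent}, we find that $Z-Z_\eta$ is constant. The constant lies in $W^G$.

The form $a\wedge\sigma^{m-1}$ is closed, because $\sigma^m=0$. On the normal cycle of the unit ball $B$ we have $a=i\beta$, and $\beta\wedge(d\beta)^{m-1}$ is a volume form. Therefore
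\begin{equation}
\label{leray}
\int_{\nc(K)}a\wedge\sigma^{m-1}=i^mc_m\quad\mbox{for all }K\in\Koo,\mbox{ where }c_m\in\R\setminus\{0\}.
\end{equation}
So every constant in $W^G$ has the form $Z_\eta$, and the first statement follows.

If $Z_\eta=0$, then $\eta\in\mathcal N$ by Proposition~\ref{current}(b). Conversely, $Z_\eta$ is constant for $\eta\in\mathcal N$. By \eqref{leray}, $\eta\mapsto Z_\eta$ maps $\mathcal N$ onto $W^G$. Its kernel has dimension $N(W)$ by Proposition~\ref{algebra}(c).
\proofbox

\section{The current of a continuous valuation}
\label{sec-currents}

In this section we prove Proposition~\ref{current}. The lemmas are stated for complex valued valuations and are applied componentwise.

A valuation is \emph{smooth} if it has the form $\mu(K)=\int_{\nc(K)}\omega$ with a smooth form $\omega$ on $S\R^n$. By Stokes' theorem, this includes the integral of a smooth function over $K$. Multiplication by $d\alpha_0$ is an isomorphism from $(n-2)$-forms to $n$-forms on each contact plane. Hence, as observed by Rumin \cite{Rum94}, there is a unique way to add a multiple of $\alpha_0$ to $\omega$ so that
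$$
T_\mu:=d\omega=\alpha_0\wedge\tau
$$
for some $\tau$. If $K_s$ are smooth bodies with support functions $h+s\varphi$, then $\nc(K_s)$ is parametrized by $u\mapsto(\nabla h(u)+s\nabla\varphi(u),u)$, and Stokes' theorem gives
\begin{equation}
\label{variation}
\frac{d}{ds}\,\mu(K_s)=\int_{\nc(K_s)}\varphi(u)\,\tau .
\end{equation}

We use the following standard fact of symplectic linear algebra.
\begin{description}
\item[$(*)$] If an $l$-form on a $2l$-dimensional symplectic space vanishes on a non-empty open set of Lagrangian planes, then it is divisible by the symplectic form. If it is also primitive, it is zero.
\end{description}
Indeed, by analyticity the form vanishes on all Lagrangian planes. The primitive $l$-forms are an irreducible module over the symplectic group, and they do not all vanish on Lagrangian planes.

\begin{lemma}
\label{frames}
Each point of $M$ has a neighbourhood $U$ for which there are smooth bodies $K_1,\dots,K_J\in\Koo$, with normal cycles through the point, and smooth $n$-forms $\gamma_1,\dots,\gamma_J$ on $U$ with the following property. Every smooth closed $n$-form $T=\alpha_0\wedge\tau$ on $U$ equals $\sum_j\tau_j\gamma_j$, where $\tau_j(x,u)$ is the value of $\tau$ on the unit tangent $(n-1)$-vector of the translate of $\nc(K_j)$ that passes through $(x,u)$.
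\end{lemma}
\proof Since $dT=0$, we have $d\alpha_0\wedge\tau=\alpha_0\wedge d\tau$. So the restriction of $\tau$ to a contact plane is primitive, and this restriction determines $T$. Consider the ellipsoids in $\Koo$ whose normal cycles pass through the given point. The tangent planes of these cycles fill an open set of Lagrangian planes. By $(*)$, evaluation on finitely many of them is injective on primitive forms. Injectivity persists at nearby points, and we take a smooth left inverse.
\proofbox

Let $\K_{\varepsilon,R}=\{K:\varepsilon B\subset K\subset RB\}$, and let $\|\mu\|_{\varepsilon,R}$ be the maximum of $|\mu|$ on this compact set. Fix a smooth probability density $\chi$ supported in $RB$. For a continuous valuation $\mu$ on $\Koo$, put
$$
\mu^\natural(K)=\int\chi(z)\,\mu\Big(\conv\big(\varepsilon B\cup(K\cap(2RB+z))\big)\Big)\,dz,\qquad K\in\K^n,
$$
where the integrand is zero if the intersection is empty. The support function of $\conv(\varepsilon B\cup L)$ on the sphere is $\max\{\varepsilon,h_L\}$, so this operation respects $L\cup L'$ and $L\cap L'$ whenever $L\cup L'$ is convex. Hence $\mu^\natural$ is a valuation on $\K^n$. It is continuous, since for almost every $z$ the body $K$ either misses $2RB+z$ or meets its interior. Moreover,
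\begin{equation}
\label{cutoff}
\mu^\natural=\mu\mbox{ on }\K_{\varepsilon,R},\qquad
|\mu^\natural|\leq\|\mu\|_{\varepsilon,3R},\qquad
\mu^\natural(K)=0\mbox{ if }K\cap3RB=\emptyset.
\end{equation}

A valuation is \emph{polynomial of degree at most $k$} if $z\mapsto\mu(K+z)$ is a polynomial of degree at most $k$ for every $K$. We need two known results.
\begin{description}
\item[(i)] If $\mu$ is continuous on $\K^n$ and polynomial of degree at most $k$, then $s\mapsto\mu(K+sL)$, $s\geq0$, is a polynomial of degree at most $n+k$ (Pukhlikov and Khovanskii \cite{PuK93}).
\item[(ii)] A continuous translation invariant valuation that is a smooth vector for the action of $\GL(n,\R)$ equals $cV(K)+\int_{\nc(K)}\omega$ with $\omega$ smooth and translation invariant (Alesker \cite{Ale06}, using the irreducibility theorem \cite{Ale01}).
\end{description}
For a polynomial $p$ of degree $k$, the valuation $\mu^\natural_p(K)=\int p(z)\mu^\natural(K+z)\,dz$ is continuous and polynomial of degree at most $k$. If $K\subset RB$, only the values of $p$ on $4RB$ enter.

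\begin{lemma}
\label{density}
For every continuous valuation $\mu$ on $\Koo$ there is a sequence of smooth valuations that converges to $\mu$ uniformly on each $\K_{\varepsilon,R}$.
\end{lemma}
\proof It suffices to treat one pair $\varepsilon,R$. On $\K_{\varepsilon,R}$, the valuation $\mu^\natural_\rho$ tends uniformly to $\mu$ along an approximate identity. It is in turn a uniform limit of valuations $\mu^\natural_p$, by the Weierstrass theorem.

The continuous valuations that are polynomial of degree at most $k$ form a Fr\'echet space with a continuous action of $\GL(n,\R)$, so the smooth vectors are dense in it. We show by induction on $k$ that a smooth vector $\phi$ is a smooth valuation. For $|J|=k$, the coefficient $\phi_J(K)$ of the monomial $z^J$ in $\phi(K+z)$ is translation invariant. It is a smooth vector, because passing to the top degree part is continuous and equivariant. Write $\phi_J=c_JV+\int_{\nc(\cdot)}\omega_J$ by (ii). Then
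$$
\phi(K)-\sum_{|J|=k}\Big(c_J\int_Kx^J\,dx+\int_{\nc(K)}x^J\omega_J\Big)
$$
is a smooth vector of degree at most $k-1$, and is zero if $k=0$.
\proofbox

\begin{lemma}
\label{estimate}
For every compactly supported smooth $(n-1)$-form $\gamma$ on $M$ there are $\varepsilon,R,C>0$ such that $|\int T_\mu\wedge\gamma|\leq C\|\mu\|_{\varepsilon,3R}$ for all smooth valuations $\mu$.
\end{lemma}
\proof Fix a smooth $K\in\Koo$. Choose $\delta,\varepsilon,R>0$ such that $K+L+z\in\K_{\varepsilon,R}$ whenever $o\in L\subset B$ and $|z|\leq\delta$. Let $\rho$ be supported in $\delta B$. By Jackson's theorem \cite{Tim63} there are polynomials $p_k$ of degree at most $2^k$ with $|\rho-p_k|\leq C8^{-k}\|\rho\|_{C^3}$ on $4RB$. Put $q_0=p_0$ and $q_k=p_k-p_{k-1}$. For $L$ as above and $0\leq s\leq1$,
$$
\mu_\rho(K+sL)=\sum_{k\geq0}\mu^\natural_{q_k}(K+sL).
$$
By (i) and \eqref{cutoff}, the $k$th term is a polynomial in $s$ of degree at most $n+2^k$, bounded on $[0,1]$ by $C8^{-k}\|\rho\|_{C^3}\|\mu\|_{\varepsilon,3R}$. By Markov's inequality, differentiation increases this bound by a factor of at most $2(n+2^k)^2$. The series of derivatives thus converges uniformly, and
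$$
\Big|\frac{d}{ds}\Big|_{s=0}\mu_\rho(K+sL)\Big|\leq C\|\rho\|_{C^3}\|\mu\|_{\varepsilon,3R}.
$$
Every $\varphi\in C^\infty(S^{n-1})$ can be written as $C\|\varphi\|_{C^2}(h_L-h_{B/2})$ with a smooth body $o\in L\subset B$. So \eqref{variation} yields
\begin{equation}
\label{product}
\Big|\int\int_{\nc(K+z)}\rho(z)\varphi(u)\,\tau\,dz\Big|\leq C\|\rho\|_{C^3}\|\varphi\|_{C^2}\|\mu\|_{\varepsilon,3R}.
\end{equation}
By Fourier expansion in local coordinates, $\rho(z)\varphi(u)$ may be replaced by any test function of $(z,u)$ supported in $\{|z|<\delta\}$, with a constant depending on that function. The map $(z,u)\mapsto(\nabla h_K(u)+z,u)$ is a diffeomorphism of $S\R^n$. Taking $K=K_j$, we obtain the required bound for the functions $\tau_j$ of Lemma~\ref{frames}, as distributions near the given point. A partition of unity finishes the proof.
\proofbox

\noindent{\bf Proof of Proposition~\ref{current}: }
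(a) Let $\mu_j\to Z$ be as in Lemma~\ref{density}. By Lemma~\ref{estimate}, the forms $T_{\mu_j}$ converge on $M$ in the sense of distributions, and the limit $T$ does not depend on the sequence. It is closed and $\alpha_0\wedge T=0$. For $g\in G$, the valuations $K\mapsto g^{-1}\mu_j(gK)$ also converge to $Z$, and their forms are $g^{-1}(g^*T_{\mu_j})$. Hence $T\in\A^n$.

Let $K_0,K_1\in\K_\rho$ be smooth, $K_s=(1-s)K_0+sK_1$, and $\varphi=h_{K_1}-h_{K_0}$. Since $(z,u)\mapsto(\nabla h_{K_s}(u)+z,u)$ is a diffeomorphism for each $s$, there is a test form $\gamma$ on $M$ such that
$$
\int_0^1\int\rho(z)\int_{\nc(K_s+z)}\varphi\,\tau\,dz\,ds=\int\alpha_0\wedge\tau\wedge\gamma
$$
for all smooth $\tau$. By \eqref{variation} and passage to the limit,
$$
Z_\rho(K_1)-Z_\rho(K_0)=\int T\wedge\gamma .
$$
Now let $d\omega=T$. Applying \eqref{variation} to the smooth form $\omega_\rho$, whose differential is $T_\rho$, we get the same value for $\int_{\nc(K_1)}\omega_\rho-\int_{\nc(K_0)}\omega_\rho$. This proves \eqref{represent} for smooth bodies, and by continuity for all bodies in $\K_\rho$.

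(b) Rumin's correction is pointwise linear in $d\omega$ and equivariant. So after adding an element of $\alpha\wedge\A^{n-2}$, we may assume that $\alpha\wedge d\omega=0$. Write $d\omega_\rho=\alpha_0\wedge\tau$. If $\omega$ represents zero, then \eqref{variation} shows that $\tau$ vanishes on $\nc(K)$ for every smooth $K\in\K_\rho$. By Lemma~\ref{frames}, each point of $M$ has a neighbourhood on which $d\omega_\rho=0$ for all $\rho$ supported sufficiently close to $o$. Hence $d\omega=0$.
\proofbox

\section{Equivariant forms}
\label{sec-forms}

This section is devoted to Proposition~\ref{algebra}. We put $w=\dim W^G$.

\begin{lemma}
\label{cohomology}
The cohomology $H^k(\A)$ has dimension $w$ for $k=0$ and $k=2n-2$, dimension $2w$ for $k=n-1$, and is zero otherwise. Every class contains a smooth form.
\end{lemma}
\proof The complex $\A$ is the tensor product of $d/dt:\D\to\D$ and the finite dimensional complex of equivariant forms on $X=G/H$. The first factor is surjective with kernel $\C$, so only the second matters.

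As $H$ is connected, the second complex is the relative Lie algebra complex $(\bigwedge(\mathfrak g/\mathfrak h)^*\otimes W)^{\mathfrak h}$, and depends only on the complexified Lie algebras. These are also the complexified Lie algebras of $\SU(m)^2$ and $\SU(m-1)^2$, and $W$ integrates to a representation of the simply connected group $\SU(m)^2$. So we get the complex of $\SU(m)^2$-equivariant $W$-valued forms on $S^{n-1}\times S^{n-1}$. Averaging over this compact connected group shows that its cohomology is $H^*(S^{n-1}\times S^{n-1})\otimes W^G$ (compare \cite{ChE48}).
\proofbox

At the base point, the complexified cotangent space of $M$ is spanned by $dt$, $a$, $\bar a$, $\Lambda^1$ and $\overline{\Lambda^1}$. The group $H$ fixes the first three. Put $\sigma_t=\Re((1+it)\sigma)$. Modulo $\alpha$, we have
\begin{equation}
\label{contact}
a\equiv(t+i)\beta,\qquad \bar a\equiv(t-i)\beta,\qquad d\alpha=\sigma_t-dt\wedge\beta .
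\end{equation}
The Lefschetz decomposition reads $\Lambda=\bigoplus_kP^k\otimes\C[\sigma]/(\sigma^{m-k})$. Since $\sigma_t$ is a combination of $\sigma$ and $\bar\sigma$ with non-zero coefficients, it follows that for every $t$
\begin{equation}
\label{lefschetz}
\Lambda\otimes\bar\Lambda=\mathcal B\oplus\sigma_t\wedge(\Lambda\otimes\bar\Lambda),
\qquad
\mathcal B=\bigoplus_{k,l}\ \bigoplus_{j<m-\max\{k,l\}}\sigma^j\wedge P^k\wedge\overline{P^l}.
\end{equation}
Let $E^k$ be the space of equivariant $k$-forms on $X$ whose value at the base point lies in $\mathcal B\otimes W$, and let $e_k=\dim E^k$. The top degree in $\mathcal B$ is $n-2$, and it is attained only for $k=l$ and $j=m-1-k$. Thus $E^{n-2}=E(W)$ and $E^{n-1}=0$.

We call the elements of $\D\otimes(E^k\oplus a\wedge E^{k-1})$ \emph{normal} $k$-forms. The normal $(n-1)$-forms are exactly the forms $a\wedge\eta(t)$.

\begin{lemma}
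\label{normal}
For $k\leq n-1$, every form in $\A^k$ is congruent modulo $\I^k$ to a unique form $\psi_0+dt\wedge\psi_1$ with $\psi_0,\psi_1$ normal. Smooth forms have smooth $\psi_0,\psi_1$.
\end{lemma}
\proof We argue at the base point; all steps are $H$-equivariant and smooth in $t$. Work modulo $\alpha$, and eliminate $\bar a$ and $\beta$ by \eqref{contact}. By \eqref{lefschetz}, the part without $dt$ is a normal form plus some $\sigma_t\wedge\gamma$. Modulo $d\alpha$, the latter equals $dt\wedge\beta\wedge\gamma$. The part containing $dt$ is then reduced by \eqref{lefschetz} and $dt\wedge\sigma_t=dt\wedge d\alpha$.

For uniqueness, let $\psi_0+dt\wedge\psi_1\equiv d\alpha\wedge(\gamma_0+dt\wedge\gamma_1)$ modulo $\alpha$, where $\gamma_0,\gamma_1$ contain neither $dt$ nor $\bar a$. Then $\psi_0=\sigma_t\wedge\gamma_0$, so both sides vanish by \eqref{lefschetz}. The form $\sigma_t$ is non-degenerate in $2n-4$ variables and $\deg\gamma_0\leq n-3$, so $\gamma_0=0$. Hence $\psi_1=\sigma_t\wedge\gamma_1$, and $\psi_1=0$.
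\proofbox

\noindent{\bf Proof of Proposition~\ref{algebra}: }
Part (a) follows from Lemma~\ref{cohomology}, because $n-1<n<2n-2$.

Let $\E^k=\A^k/\I^k$. If $\psi$ is a normal $k$-form with $k\leq n-2$, then the component $\psi_1$ of $d\psi$ in Lemma~\ref{normal} has the form
\begin{equation}
\label{ode}
\psi'(t)+A_k(t)\psi(t),
\end{equation}
where $A_k$ is a smooth matrix of size $e_k+e_{k-1}$. This operator is surjective, both on distributions and on smooth functions. Consequently, for $k\leq n-1$ every element of $\E^k$ becomes normal after subtracting an exact one, and smoothness is preserved. For $k=n-1$ this is (b).

We turn to (c). First, $H^k(\I)=0$ for $k\leq n-1$. Indeed, an element of $\I^k$ can be written as $\alpha\wedge\gamma+d(\alpha\wedge\gamma')$. If it is closed, then $d\alpha\wedge\gamma\equiv0$ modulo $\alpha$, and this forces $\alpha\wedge\gamma=0$ because $\deg\gamma\leq n-2$. Hence $H^k(\E)\cong H^k(\A)$ for $k\leq n-2$, and $H^{n-1}(\A)$ injects into $\E^{n-1}/d\E^{n-2}$.

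For $k\leq n-2$, let $\cS^k\subset\E^k$ consist of the normal forms whose differential is normal. This is the kernel of \eqref{ode}. So it consists of smooth forms and has dimension $e_k+e_{k-1}$. By the reduction above, every closed element of $\E^k$ is cohomologous to an element of $\cS^k$, and every exact normal element of $\E^{k+1}$ lies in $d\cS^k$. By Lemma~\ref{cohomology}, the complex
$$
0\to\cS^0\to\dots\to\cS^{n-2}\to d\cS^{n-2}\to0
$$
therefore has cohomology only in degree $0$, of dimension $w$. Since $n$ is even, its Euler characteristic gives
$$
\dim d\cS^{n-2}=\sum_{k=0}^{n-2}(-1)^k(e_k+e_{k-1})-w=N(W)-w .
$$
Now $\mathcal N$ is the space of normal $(n-1)$-forms whose class lies in the image of $H^{n-1}(\A)$. It maps onto this image with kernel $d\cS^{n-2}$, and each class has a smooth normal representative. So $\mathcal N$ consists of smooth functions and has dimension $N(W)-w+2w$.
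\proofbox

\section{Continuity of the coefficients}
\label{sec-regularity}

Here we prove Proposition~\ref{regularity}. Let $a\wedge\eta(t)$ represent the continuous valuation $Z$, and fix $s_0\in\R$. We compare a body on a piece of whose boundary $t$ equals $s$ with a perturbation on which the values of $t$ are spread out. The first body sees $\eta(s)$, and the second sees only an average of $\eta$.

\subsection{Spiral hypersurfaces}

Near the ray through $e_1$ we use the coordinates
$$
x=e^{l+i\theta}(1,\omega),\qquad l\in\R,\quad y=(\theta,\omega)\in\R\times\C^{m-1}.
$$
The vector fields $x$ and $ix$ are $\partial_l$ and $\partial_\theta$. A region $\{l\leq\gamma(y)\}$ has outer conormal $dl-d\gamma$. The complex linear functional with this real part takes the value $1+i\,\partial_\theta\gamma$ at $x$. So on the boundary of the region,
\begin{equation}
\label{tgraph}
t=\partial_\theta\gamma .
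\end{equation}

Let $q$ be a positive definite real quadratic form on $\C^{m-1}$, and let $\gamma_s(y)=s\theta-q(\omega)$. Its graph is invariant under $x\mapsto e^{(s+i)\theta}x$, and $t=s$ on it. With $x=(x_1,x')$, a defining function is $\Re((1+is)\log x_1)+q(x'/x_1)$. The tangent vectors at $e_1$ are $v=(i\lambda/(1+is),v')$ with $\lambda\in\R$, and the Hessian of the defining function takes on them the value
$$
\frac{\lambda^2}{1+s^2}+2q(v').
$$
Thus the graph has positive curvature near $e_1$.

\begin{lemma}
\label{elliptic}
Let $\Pi_q$ be the tangent plane, over $y=0$, of the lift to $M$ of the graph of $\gamma_{s_0}$. There are positive definite forms $q_1,\dots,q_J$ such that no non-zero $\psi\in E(W)$ has $a\wedge\psi$ vanishing on all the planes $\Pi_{q_j}$.
\end{lemma}
\proof The point of the lift over $y=0$ is $(s_0,e_1,e_1^*)$. The tangent vector $\partial_\theta$ moves $(x,\zeta)$ in the direction $(s_0+i)(x,-\zeta)$. Hence $a(\partial_\theta)=s_0+i\neq0$, while $\Lambda^1$ and $\overline{\Lambda^1}$ annihilate $\partial_\theta$. Let $q(\cdot,\cdot)$ be the bilinear form of $q$. In the coordinates $(x',\zeta')$ dual to $\Lambda^1$, the $\omega$-directions span the plane
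$$
L_q=\big\{(v',\xi'):\ \Re\big((1+is_0)\xi'\big)=2q(v',\cdot)\big\}.
$$
So $a\wedge\psi$ vanishes on $\Pi_q$ if and only if $\psi$ vanishes on $L_q$.

The planes $L_q$ form an open set of Lagrangian planes for $\sigma_{s_0}$. If $\psi$ vanishes on all of them, it is divisible by $\sigma_{s_0}$ according to $(*)$, and is zero by \eqref{lefschetz}. Since $E(W)$ is finite dimensional, finitely many $q$ suffice.
\proofbox

Let $q$ be one of the $q_j$, and let $s$ vary in a small interval $I$ around $s_0$. The function $\Gamma_s=e^{l-\gamma_s}$ is $1$-homogeneous. By the curvature computation, it is convex on a convex open cone around $e_1$ that does not depend on $s$. Let $C$ be a smaller closed cone around $e_1$. For small $b>0$, the function
$$
\widetilde\Gamma_s(x)=\max\Big\{b|x|,\ \sup_{x_0\in C\setminus\{o\}}d\Gamma_s(x_0)(x)\Big\}
$$
agrees with $\Gamma_s$ on $C$ and is the gauge function of a body in $\Koo$.

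Let $D=\{|y|\leq\delta\}$ be so small that the rays over $D$ lie in the interior of $C$, and put
$$
v(y)=\max\{\delta^2-|y|^2,0\}^3 .
$$
We regard $v$ as a $0$-homogeneous $C^2$ function of $x\neq o$ that vanishes outside the rays over $D$. For small $\varepsilon\geq0$, the function $e^{-\varepsilon v}\widetilde\Gamma_s$ is locally convex away from $o$, since positivity of the curvature is a $C^2$-open condition. It is therefore the gauge function of a body $K_{s,\varepsilon}\in\Koo$, which depends continuously on $(s,\varepsilon)$. Over $D$, its boundary is the graph of $\gamma_s+\varepsilon v$. Elsewhere, $K_{s,\varepsilon}$ and $K_{s,0}$ coincide, and so do their normal cycles.

Write $v_\theta=\partial_\theta v$. By \eqref{tgraph}, we have $t=s+\varepsilon v_\theta(y)$ over $D$. For $\psi\in E(W)$, the pullback of $a\wedge\psi$ to this part of $\nc(K_{s,\varepsilon})$ is $c(s,\varepsilon,y)\psi\,dy$ with a linear map $c(s,\varepsilon,y):E(W)\to W$. The map $c$ is smooth in $(s,\varepsilon)$, and all its derivatives in these variables are jointly continuous.

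\begin{lemma}
\label{identity}
For small $\varepsilon$, the following identity holds between distributions in $s\in I$:
$$
Z(K_{s,\varepsilon})-Z(K_{s,0})=\int_Dc(s,\varepsilon,y)\,\eta\big(s+\varepsilon v_\theta(y)\big)\,dy-\Big(\int_Dc(s,0,y)\,dy\Big)\eta(s).
$$
\end{lemma}
\proof Let $\varphi\in C_c^\infty(I)$, and let $\rho$ be supported near $o$. By \eqref{represent}, $Z_\rho(K_{s,\varepsilon})-Z_\rho(K_{s,0})$ is the difference of the integrals of $(a\wedge\eta)_\rho$ over the parts of the two normal cycles lying over $D$. Multiply by $\varphi(s)$ and integrate in $s$.

Let $t(s,\varepsilon,y,z)$ be the value of $t$ at the point of $\nc(K_{s,\varepsilon})$ over $y$, after translation by $z$. Then $\partial_st=1$ for $z=0$, so $\partial_st>0$ for small $z$. If $\eta$ is smooth, we may substitute $t$ for $s$ with $y$ and $z$ fixed. This turns the result into $\int\rho(z)\,\eta(\Phi_z)\,dz$. Here $\Phi_z$ is a matrix valued test function that does not depend on $\eta$ and is continuous in $z$ in the $C_c^\infty$ topology. Both expressions are continuous in $\eta\in\D\otimes E(W)$, so they agree for every $\eta$.

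Along an approximate identity, the limit is $\eta(\Phi_0)$. This is the right hand side of the lemma applied to $\varphi$. The left hand side converges by the continuity of $Z$.
\proofbox

\subsection{Proof of Proposition~\ref{regularity}}

We apply the construction to each $q_j$ and denote the resulting maps by $c_j$. By Lemma~\ref{elliptic}, the map $(c_j(s_0,0,0))_j:E(W)\to W^J$ is injective. If $\delta$ and $I$ are small, then $(\int_Dc_j(s,0,y)\,dy)_j$ is injective for $s\in I$, and has a left inverse depending smoothly on $s$.

Average the identities of Lemma~\ref{identity} over $\varepsilon$ with a smooth probability density of compact support in $(0,\varepsilon_0)$, and apply the left inverse. For every sufficiently small $\varepsilon_0>0$ we obtain
\begin{equation}
\label{bootstrap}
\eta=\Psi+\mathcal R\eta\ \mbox{ on }I,\qquad
\mathcal R\eta(s)=\int_D\int b(s,\varepsilon,y)\,\eta\big(s+\varepsilon v_\theta(y)\big)\,d\varepsilon\,dy .
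\end{equation}
Here $\Psi$ is continuous. The matrix $b$ has the same regularity as $c$ and has compact support in $\varepsilon\in(0,\varepsilon_0)$.

Clearly $\mathcal R$ maps continuous functions to continuous functions. We claim that for $\varphi\in C_c^\infty(I)$ and every $\kappa\in\R$,
\begin{equation}
\label{gain}
\varphi\mathcal R:H^\kappa(\R)\to H^{\kappa+1/3}(\R)\quad\mbox{is bounded},
\end{equation}
where $H^\kappa$ is the Sobolev space. We have $\varphi\mathcal R\eta(s)=\frac1{2\pi}\int e^{i\lambda s}p(s,\lambda)\hat\eta(\lambda)\,d\lambda$ with
$$
p(s,\lambda)=\varphi(s)\int_D\int b(s,\varepsilon,y)\,e^{i\lambda\varepsilon v_\theta(y)}\,d\varepsilon\,dy .
$$
On $D$ we have $v_\theta=-6\theta(\delta^2-|y|^2)^2$, so $|v_\theta|^{-1/3}$ is integrable over $D$. One integration by parts in $\varepsilon$ now gives
$$
|\partial_s^kp(s,\lambda)|\leq C_k\int_D\min\{1,|\lambda v_\theta(y)|^{-1}\}\,dy\leq C_k'(1+|\lambda|)^{-1/3}.
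$$
On the Fourier side, $\varphi\mathcal R$ thus has a kernel bounded by $C_k''(1+|\lambda'-\lambda|)^{-k}(1+|\lambda|)^{-1/3}$ for every $k$. Peetre's and Young's inequalities yield \eqref{gain}.

Suppose that near $s_0$, the distribution $\eta$ is the sum of a continuous function and an element of $H^\kappa$. This is true for some $\kappa$, because distributions have locally finite order. Choose $\varepsilon_0$ so small that, for $s$ close to $s_0$, the term $\mathcal R\eta(s)$ involves only this neighbourhood of $s_0$. By \eqref{bootstrap} and \eqref{gain}, the same statement holds on a smaller neighbourhood with $\kappa+\frac13$ in place of $\kappa$. After finitely many steps we reach $\kappa>\frac12$, and then $\eta$ is continuous near $s_0$.
\proofbox

This completes the proof of Theorem~\ref{main}.

\section{Tensor valued and real valued valuations}
\label{sec-explicit}

\noindent{\bf Proof of Theorem~\ref{tensor}: }
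The group $H$ acts holomorphically on $P^k\otimes S^p\C^m$, so
$$
\big(P^k\otimes\overline{P^k}\otimes W_{p,q}\big)^H=(P^k\otimes S^p\C^m)^H\otimes\overline{(P^k\otimes S^q\C^m)^H}.
$$
By Theorem~\ref{main}, it suffices to show that the forms of degree $k$ in $\mathcal G_p$ give a basis of $(P^k\otimes S^p\C^m)^H$ at the base point.

If $m=2$, then $H$ is trivial, $P^0=\C$, and $P^1$ has the basis $\Theta,\Theta^*$. The vectors $x,Y$ are a basis of $\C^2$, and the claim follows.

Let $m\geq3$, and write $\C^m=\C e_1\oplus U$ with $U=\ker e_1^*$. Then $S^p\C^m=\bigoplus_{j\leq p}e_1^{p-j}S^jU$. As a $\GL(U)$-module, $P^k$ is self-dual. It is the sum of the spaces of primitive forms of bidegree $(k_1,k_2)$ in $(dx,d\zeta)$, $k_1+k_2=k$. These are irreducible, and the highest weights that occur, each once, are the sequences
$$
(1,\dots,1,0,\dots,0,-1,\dots,-1)
$$
with $m-1$ entries, of which $k$ are non-zero. Such a module is isomorphic to $S^jU$ over $H$ if and only if its weight differs from $(j,0,\dots,0)$ by a multiple of $(1,\dots,1)$. This leaves six cases:
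$$
\begin{array}{c|c|c|c}
j&\mbox{weight}&k&\mbox{invariant}\\ \hline
0&(0,\dots,0)&0&1\\
0&\pm(1,\dots,1)&m-1&\Theta,\ \Theta^*\\
1&(1,0,\dots,0)&1&Dx\\
1&(0,-1,\dots,-1)&m-2&Y\\
2&(1,-1,\dots,-1)&m-1&Y\wedge Dx
\end{array}
$$
At the base point, each listed form is a non-zero invariant element of $\Lambda^k\otimes S^jU$. The first five involve only the $dx_i$ or only the $d\zeta_i$, so they are primitive. The last is primitive because $S^2U$ occurs in no $P^k$ with $k<m-1$. This proves the claim.

It remains to count pairs of equal degree. For $m\geq4$ and $p\geq q$, their number is $5$ for $(p,q)=(0,0),(1,0)$; it is $7$ for $(1,1)$ and for $(p,0)$, $p\geq2$; it is $9$ for $(p,1)$, $p\geq2$; and it is $12$ for $q\geq2$. For $m=3$, the forms $Dx$ and $Y$ have the same degree, which adds two pairs whenever $p,q\geq1$. For $m=2$ there are $5(p+1)(q+1)$ pairs. Summation over $p+q=r$ gives the table.
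\proofbox

Every $A\in\mathcal G_p$ satisfies $g^*A=(\det g)^{\kappa(A)}gA$ for $g\in\GL(m,\C)$. The integer $\kappa(A)$ is additive under products. It is $1$ for $\Theta$, it is $-1$ for $\Theta^*$ and $Y$, and it is $0$ for $x$ and $Dx$. Collecting terms in Theorem~\ref{tensor}, we write a $W_{p,q}$-valued valuation as a finite sum $Z=\sum Z_{\kappa,\kappa'}$, where
\begin{equation}
\label{weights}
Z_{\kappa,\kappa'}(gK)=(\det g)^\kappa\,(\overline{\det g})^{\kappa'}\,gZ_{\kappa,\kappa'}(K)\qquad\mbox{for }g\in\GL(m,\C).
\end{equation}
The scalars $\lambda\in\C\setminus\{0\}$ act on these components by distinct characters. So each component is a finite linear combination of the maps $K\mapsto Z(\lambda K)$.

The invariant form $\beta\wedge\Theta\wedge\bar\Theta$ is a non-zero multiple of the contraction of the volume form of $\R^n$ with $x$, as one sees at the base point. Hence there is a constant $c\neq0$ such that, for continuous $\varphi$ on $M$,
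\begin{equation}
\label{cone}
\int_{\nc(K)}\varphi\,\beta\wedge\Theta\wedge\bar\Theta=c\int_{\partial K}\varphi(x,\nu)\,\Re\langle x,\nu\rangle\,d\Hm^{n-1}.
\end{equation}

\noindent{\bf Proof of Theorem~\ref{scalar}: }
We first allow complex values. By \eqref{contact}, modulo $\alpha$ and $d\alpha$,
\begin{equation}
\label{leray2}
a\equiv(t+i)\beta,\qquad a\wedge\sigma^{m-1}\equiv(t+i)^m\beta\wedge(d\beta)^{m-1}.
\end{equation}
So Theorem~\ref{tensor} gives five components. They are the integrals of $f(t)\,\beta$ multiplied by
$$
\Theta\wedge\bar\Theta,\qquad\Theta^*\wedge\overline{\Theta^*},\qquad\Theta\wedge\overline{\Theta^*},\qquad\Theta^*\wedge\bar\Theta,\qquad(d\beta)^{m-1},
$$
and their weights $(\kappa,\kappa')$ are $(1,1)$, $(-1,-1)$, $(1,-1)$, $(-1,1)$ and $(0,0)$.

By \eqref{cone}, the first component has the form of the first integral in the theorem. If $Z$ has weight $(-1,-1)$, then $K\mapsto Z(K^*)$ is a continuous invariant valuation of weight $(1,1)$, and conversely. This gives the second integral. If $Z$ is real, then the third and fourth components are complex conjugate and the others are real. The representation follows, and so does the statement about $\GL(m,\C)$.

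For uniqueness, we use $d\Theta=m\,a\wedge\Theta$ and $d\Theta^*=-m\,a\wedge\Theta^*$. Together with \eqref{contact}, these show that the integral vanishes for $f=t$ in the first two components, and for $f=1$ in the next two. By \eqref{leray} and \eqref{leray2}, it vanishes for $f=\Im(1+it)^m$ in the last. By Theorem~\ref{main}, the kernel has dimension $5$, so there are no further relations. Finally, $f=t$ in the first component corresponds to a multiple of $F_1=\Im z$, and the assertion about $F_2$ follows by polarity.
\proofbox

\section{The origin on the boundary}
\label{sec-boundary}

We prove Theorem~\ref{boundary} with the help of three lemmas. The first concerns the components of weight $(0,0)$. We regard the elements of $W_{p,q}$ as polynomials in $\xi\in(\C^m)^*$ and $\bar\xi$.

\begin{lemma}
\label{weightzero}
A continuous $\GL(m,\C)$-equivariant valuation $Z:\Ko\to W_{p,q}$ is constant if $p+q=0$, and is zero otherwise.
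\end{lemma}
\proof By continuity, $Z(gK)=gZ(K)$ for all complex linear maps $g$. For $p+q=0$, take $g=0$. Let $r=p+q\geq1$. Taking $g=\xi(\cdot)e_1$, we get $Z(K)(\xi)=\phi(\xi(K))$ for a continuous valuation $\phi$ on the planar bodies containing $0$. In particular,
$$
P(b,c)=\phi(\conv\{0,b,c\})=Z(\conv\{o,e_1,e_2\})(be_1^*+ce_2^*)
$$
is a polynomial in the real coordinates of $b,c\in\C$. It is symmetric in $b,c$ and homogeneous of degree $r$.

The identity $P(b,\lambda b)=P(b,0)$ holds for $0\leq\lambda\leq1$, hence for all real $\lambda$. Thus $P(b,0)=P(b,2b)=P(2b,0)=2^rP(b,0)$, and $\phi$ vanishes on segments with endpoint $0$. For $b_\lambda=(1-\lambda)b+\lambda c$, the valuation property now gives
$$
P(b,c)=P(b,b_\lambda)+P(b_\lambda,c).
$$
This holds at first for $0\leq\lambda\leq1$ and $b,c$ independent over $\R$, and then identically. Take $\lambda=2$. As $c$ is the midpoint of $b$ and $b_2$, we also have $P(b,b_2)=P(b,c)+P(c,b_2)$. Combining the two equations gives $2P(c,b_2)=0$, so $P=0$.

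Cutting a polygon first along a line through $0$, and then along rays from $0$, shows that $\phi$ vanishes on all polygons containing $0$. By continuity, $\phi=0$.
\proofbox

In the plane $\C$, we define $t$ by the same formula as before.

\begin{lemma}
\label{planar}
Let $f:\R\to\C$ be continuous, and let $\psi(x,\nu)$ be either $|x|x^p\bar x^q$ or $\bar\nu$. Suppose that $\phi(A)=\int_{\partial A}f(t)\psi\,d\Hm^1$ extends from $\K^2_{(o)}$ to a continuous valuation on $\K_o^2$. Then $f$ has finite limits at $\pm\infty$.
\end{lemma}
\proof For large $s$, let $\Sigma_s$ be the arc $2e^{(s+i)\theta}$, $-\frac{\log2}{s}\leq\theta\leq0$. It joins a point $b_s$ of modulus $1$ to the point $2$, and $t=s$ on it. Put
$$
S_s=\conv(\{0,2i\}\cup\Sigma_s),\qquad\Delta_s=\conv\{0,b_s,2i\},\qquad D_s=\conv\{b_s,2i,-\varepsilon(1+i)\}.
$$
If $\varepsilon>0$ is small, depending on $s$, then $S_s\cup D_s$ is convex and $S_s\cap D_s=\Delta_s$. Both $D_s$ and $S_s\cup D_s$ have $0$ in their interior. Therefore
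$$
\phi(S_s)-\phi(\Delta_s)=\phi(S_s\cup D_s)-\phi(D_s)
=f(s)\int_{\Sigma_s}\psi+\int_{[2,2i]}f(t)\psi-\int_{[b_s,2i]}f(t)\psi .
$$
Let $s\to\infty$. The bodies $S_s$ and $\Delta_s$ converge, so the left hand side converges. The last integral converges, because the line through $1$ and $2i$ misses $0$. Finally, $\int_{\Sigma_s}\psi$ tends to $\int_1^2\psi(x,-i)\,dx\neq0$. Hence $f(s)$ converges. The mirror image of this construction treats $s\to-\infty$.
\proofbox

\begin{lemma}
\label{null}
If $K\in\Ko$ has dimension at least $n-1$, then $\langle x,\nu\rangle\neq0$ at $\Hm^{n-1}$-almost every point of $\partial K$.
\end{lemma}
\proof If $\dim K=n-1$, then $\nu$ is constant up to sign, and the exceptional set lies in a complex hyperplane.

Let $\dim K=n$, and write $(\cdot,\cdot)=\Re\langle\cdot,\cdot\rangle$. Suppose that the exceptional set has positive measure. By Alexandrov's theorem, it has a density point $x$ at which $\nu$ is differentiable, with a symmetric positive semidefinite derivative $S$. Differentiating $(ix,\nu)=0$ gives
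$$
(iv,\nu)+(ix,Sv)=0\quad\mbox{for all tangent vectors }v.
$$
The vector $v=ix$ is tangent and $(x,\nu)=0$, so $(ix,S(ix))=0$, whence $S(ix)=0$. Thus $(iv,\nu)=0$ for all tangent $v$. This is false for $v=i\nu$.
\proofbox

\noindent{\bf Proof of Theorem~\ref{boundary}: }
The integrals in the theorem are taken with respect to a multiple of the $(n-1)$st support measure of $K$. This measure is a weakly continuous valuation \cite[Section 4.2]{Sch14}. The integrands containing $F_j$ are continuous on $\{\Re\langle x,u\rangle\geq0\}$. Those containing $f_j$ are locally bounded, and by Lemma~\ref{null} they are continuous almost everywhere for each $K$. So all the integrals are continuous valuations on $\Ko$. They are equivariant on the dense subset $\Koo$ by \eqref{cone}, since for $m=2$ we have $Y=\pm\nu^\sharp/\langle x,\nu\rangle$.

For the converse, we may complexify and assume that $Z$ takes values in $W_{p,q}$. Each component $Z_{\kappa,\kappa'}$ of $Z|_{\Koo}$ is a combination of the maps $K\mapsto Z(\lambda K)$. So it extends to a continuous valuation on $\Ko$ satisfying \eqref{weights}, and we may assume that $Z=Z_{\kappa,\kappa'}\neq0$.

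Choose $K$ and $\xi$ with $Z(K)(\xi)\neq0$. Let $g_\lambda$ multiply a non-zero vector of $\ker\xi$ by $\lambda$ and fix a complementary complex hyperplane. Then $\xi\circ g_\lambda=\xi$, so
$$
Z(g_\lambda K)(\xi)=\lambda^\kappa\bar\lambda^{\kappa'}Z(K)(\xi).
$$
This converges as $\lambda\to0$ in $\C$. Hence $\kappa=\kappa'=0$ or $\kappa+\kappa'>0$. The first case is settled by Lemma~\ref{weightzero}.

In the second case, we inspect $\mathcal G_p$. Always $\kappa(A)\leq1$, with equality only for $A=x^p\Theta$, which has degree $m-1$. A form of degree $m-1$ with $\kappa(A)=0$ exists only if $m=2$, and it is $x^{p-1}Y\Theta$. By \eqref{cone}, it follows that on $\Koo$ either
$$
Z(K)=\int_{\partial K}f(t)\,|\langle x,\nu\rangle|\,x^p\bar x^q\,d\Hm^{n-1},
$$
or $m=2$ and, up to complex conjugation,
$$
Z(K)=\int_{\partial K}f(t)\,x^{p-1}\nu^\sharp\,\bar x^q\,d\Hm^3,
$$
with a continuous function $f$ on $\R$.

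We evaluate these formulas on $K=A\times C$, where $A\in\K^2_{(o)}$ varies and $C\subset\C^{m-1}$ is a fixed body with the origin in its interior. In the first case,
$$
Z(A\times C)(e_1^*)=V(C)\int_{\partial A}f(t)\,|x|x^p\bar x^q\,d\Hm^1+c\int_Ax^p\bar x^q\,d\Hm^2
$$
for a constant $c$. In the second case, the part $A\times\partial C$ does not contribute at $e_2^*$, and
$$
Z(A\times C)(e_2^*)=\int_Cx^{p-1}\bar x^q\,d\Hm^2\cdot\int_{\partial A}f(t)\,\bar\nu\,d\Hm^1 .
$$
The first factor is non-zero if $C$ is a thin neighbourhood of $[0,1]$. In both cases Lemma~\ref{planar} applies, so $f$ has finite limits at $\pm\infty$.

Thus $f(t)$, as a $0$-homogeneous function of $\langle x,\nu\rangle$, extends continuously to $\{\Re z\geq0\}\setminus\{0\}$. By the first part of the proof and density, the two formulas hold on all of $\Ko$. The tensors $x^p\bar x^q$ with $p+q=r$ span the same complex space as the tensors $x^{r-j}\odot(ix)^j$, with a constant matrix of transition. Taking real parts gives the form stated in the theorem.
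\proofbox

\end{document}
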